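\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fl}{\mathbb F_\ell}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Proj}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\Fb}{\overline F}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}

\title{A polylogarithmic description of the maximal pro-$2$ Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal pro-$2$ Galois group of any field of characteristic
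zero is the group of symmetries of paths in its hyperplane arrangements that
commute with linear maps. Hyperplane arrangements therefore compute motivic
cohomology with $2$--power coefficients in every weight. For every prime
$\ell$, the $\ell$--adic multiple polylogarithms detect the whole maximal
pro-$\ell$ Galois group, provided the field contains the $\ell$th roots of
unity.
\end{abstract}

\maketitle

\section*{Introduction}

By work of Bloch, Wigner, Dupont, Sah and Suslin, the indecomposable $K_3$ of a
field is described up to torsion by cross-ratios and the five term relation; see
\cite{Suslin}. To see the torsion one needs more information. Neumann
\cite{Neumann} adds to each cross-ratio a flattening, which is a choice of two
logarithms. Dupont and Zickert \cite{DZ} obtain flattenings from logarithms of
determinants. They show that the resulting extended Bloch group is
$H_3(\SL(2,\C))$ modulo a subgroup of order two, and that it carries twice the
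Cheeger--Chern--Simons class. Thus, in weight two, motivic cohomology is
governed by linear algebra together with choices of paths.

It has long been expected that linear algebra suffices in all weights.
Conjectures of this kind were made by Beilinson, MacPherson and Schechtman
\cite{BMS} and by Goncharov \cite{Goncharov}. They have two halves: multiple
polylogarithms should generate the functions on the Galois group of mixed Tate
motives, and all their relations should come from linear configurations. Kupers,
Rudenko and Sierra give a precise version with rational coefficients in
\cite{KRS1} and prove it for number fields in \cite{KRS2}.

We prove both halves of an \'etale version, at the prime $2$, for every field
$F$ of characteristic zero. A flattening is a homology class of paths in
$\C\backslash\{0,1\}$. We replace it by a pro-$\ell$ homotopy class of paths
between $F$--points in the complement of finitely many $F$--hyperplanes. Let
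$\A(F)$ be the group of those symmetries of such paths that respect composition
and commute with linear maps. Suppose that $F$ contains the $\ell$th roots of
unity, and let $F(\ell)$ be its maximal pro-$\ell$ extension. We show that
\[\Gal(F(\ell)/F)\longrightarrow \A(F)\]
is always split injective. It is an isomorphism when $\ell=2$, and also when the
absolute Galois group of $F$ is pro-$\ell$. With Voevodsky's theorem this gives,
for $\ell=2$,
\[H^i(F,\Z/2^r(n))\cong H^i(\A(F),\Z/2^r(n)),\qquad i\leq n.\]
If $F\subset\C$, the group $\A(F)$ is defined by the topology of complex
hyperplane arrangements with coefficients in $F$. In particular we obtain a
description of $\Gal(\Q(2)/\Q)$ in which no algebraic extension of $\Q$ appears.

The closest earlier results come from anabelian geometry. Anderson and Ihara
\cite{AI} describe the field cut out by the pro-$\ell$ fundamental group of a
given punctured line. Pop \cite{Pop} and Pop and Topaz \cite{PT} recover the
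full absolute Galois group from towers of pro-$\ell$ fundamental groups, in the
second case from line arrangements. Their varieties necessarily have boundary
components that are not defined over the ground field. When the field is
algebraically closed our statement is close to theirs. In general the difficulty
is that all our hyperplanes, points and maps are rational, so the extensions of
$F$ have to be found inside the path groups. We find a Kummer extension $E/F$ as
the set of fixed points of a rational projective transformation of order $\ell$,
and we reach these points by Smith theory. Lochak and Schneps \cite{LS}, with
Scheiderer, used automorphisms of finite order in a similar way for special
points of $M_{0,4}$ and $M_{0,5}$.

The paper is arranged as follows. Section~\ref{prelim} collects what we need
about paths, arrangements and fixed points. Section~\ref{group} introduces the
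group $\A(F)$. In Section~\ref{extension} we extend a symmetry from $F$ to a
Kummer extension. In Section~\ref{relation} we show that there are no nontrivial
symmetries over a field in which polynomials of degree at most $\ell$ split, and
we deduce the main theorem. The appendix proves two standard facts about
arrangements.

\begin{remark*}
Our results concern finite coefficients and take no account of the weight
filtration. They do not prove the rational conjectures above, nor do they decide
whether the Cheeger--Chern--Simons class is injective. For odd $\ell$ and a
general field we have not been able to prove surjectivity.
\end{remark*}

\section{Preliminaries}\label{prelim}

We fix a prime $\ell$ and a field $F$ of characteristic zero containing a
primitive $\ell$th root of unity $\zeta$. For $\ell=2$ the last condition is
empty. All extensions of $F$ are taken inside an algebraic closure $\Fb$, and
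$G_F=\Gal(\Fb/F)$.

\subsection{Paths}
Let $X$ be a connected scheme over $\Fb$. For $x,y\in X(\Fb)$, a \emph{path}
from $x$ to $y$ is an isomorphism between the fibre functors at $x$ and $y$ on
the finite \'etale covers of $X$ whose monodromy is an $\ell$--group. The paths
form a profinite set $\Pi X(x,y)$. We compose paths from left to right, and we
write $\pi(X,x)$ for the pro-$\ell$ group $\Pi X(x,x)$. The universal pro-$\ell$
cover $\widetilde X$ based at $x$ has fibre $\Pi X(x,y)$ over $y$. We call $X$
\emph{aspherical} if $H^j(\widetilde X,\Fl)=0$ for $j>0$.

Paths and cohomology of a variety over a subfield are always taken over $\Fb$.
Both are compatible with directed inverse limits of affine schemes. By the
Lefschetz principle and the comparison theorems, statements about finitely many
varieties may be checked topologically over $\C$. For instance, if $X'$ is a
dense open subset of a smooth connected variety $X$, then
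$\pi(X',x)\to\pi(X,x)$ is onto, and its kernel is the closed normal subgroup
generated by the meridians of the removed divisors.

\subsection{Arrangements}
Let $V\neq0$ be a finite-dimensional vector space over $F$, and let $\Proj(V)$
be the variety of its lines. By an \emph{arrangement over $F$} we mean the
complement in $\Proj(V)$ of the zero sets of finitely many, and at least one,
nonzero $F$--linear forms. A \emph{linear map} between arrangements is a
morphism induced by an $F$--linear map of vector spaces. Complements of
$F$--hyperplanes in an affine space are called affine arrangements, and
affine-linear maps between them are linear maps.

For a finite nonempty set $\Sigma\subset\Proj(V)(\Fb)$, let $X(V,\Sigma)$ be the
intersection of all arrangements over $F$ that contain $\Sigma$. We regard it as
an affine scheme over $\Fb$. Let $\Pi(V,\Sigma)$ be its groupoid of paths
between points of $\Sigma$. This is the inverse limit of the corresponding
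groupoids for the individual arrangements, and it maps onto each of them.

The following is proved in the appendix.

\begin{lemma}\label{standard}
\textup{(a)} Let $B$ be a smooth connected variety, and let $c_1,\dots,c_k$ be
regular functions taking distinct values at each point of $B$. Put
\[Z=\{(b,s)\in B\times\Aff^1\mid s\neq c_i(b)\text{ for all }i\},\]
and let $Z_b$ be a fibre. Then $1\to\pi(Z_b)\to\pi(Z)\to\pi(B)\to1$ is exact.

\textup{(b)} Every arrangement in $\Aff^1$ is aspherical, and so is every
$X(V,\Sigma)$.
\end{lemma}

\subsection{Fixed points}
The next lemma says that the fixed locus of an automorphism of order $\ell$ can
be read off from paths.

\begin{lemma}\label{smith}
Let $T$ be a projective transformation of order $\ell$, and let $Z$ be the
intersection of a directed family of $T$--stable arrangements. Assume that $Z$
is aspherical.
\begin{enumerate}
\item[(a)] If $X$ is a component of the fixed locus $Z^T$ and $x,y\in X(\Fb)$,
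then the map $\Pi X(x,y)\to\Pi Z(x,y)^T$ is bijective.
\item[(b)] If $Z^T$ is finite and $x\in Z(\Fb)$, then
$\delta\mapsto\delta\cdot(T\delta)^{-1}$ is a bijection
\[\coprod_{o\in Z^T}\Pi Z(x,o)\longrightarrow
\{\gamma\in\Pi Z(x,Tx)\mid \gamma\cdot T\gamma\cdots T^{\ell-1}\gamma=1\}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be a lift of $T$ to $\widetilde Z$ with $t^\ell=1$. We claim that the
fixed locus $\widetilde Z^t$ has the $\Fl$--cohomology of a point.

The scheme $\widetilde Z$ is a directed inverse limit of affine varieties $Y$ on
which $t$ acts. One may take the covers of the given arrangements that
correspond to open characteristic subgroups. All $Y$ have the same dimension
$d$. For $N>2d$, the localization theorem of Smith theory
\cite[Chapter VII]{Bredon} gives isomorphisms, natural in $Y$,
\[H^N_{\langle t\rangle}(Y,\Fl)\cong H^N_{\langle t\rangle}(Y^t,\Fl)
\cong\bigoplus_jH^j(Y^t,\Fl).\]
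Pass to the direct limit. Since $Z$ is aspherical, the left side becomes
$H^N(\Z/\ell,\Fl)=\Fl$. The ring $H^*(\widetilde Z^t,\Fl)$ is therefore
one-dimensional, which proves the claim.

Base $\widetilde Z$ at $x$. The lifts of $T$ are given on fibres by
$\epsilon\mapsto\gamma\cdot T\epsilon$, where $\gamma\in\Pi Z(x,Tx)$. Such a
lift has order $\ell$ exactly when
$\gamma\cdot T\gamma\cdots T^{\ell-1}\gamma=1$.

For (a), take $\gamma=1$. The fixed locus $\widetilde Z^t$ is a union of
connected components of the preimage of $Z^T$. By the claim it is a single
component, so it is a connected pro-$\ell$ cover of $X$. Its first cohomology
vanishes, so it is the universal pro-$\ell$ cover of $X$. Its fibre over $y$ is
thus both $\Pi X(x,y)$ and $\Pi Z(x,y)^T$.

For (b), the fixed locus of any lift of order $\ell$ is a nonempty connected
profinite set, hence a single point. In other words, there is exactly one path
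$\delta$ from $x$ to a point of $Z^T$ with $\gamma\cdot T\delta=\delta$.
\end{proof}

\section{The group of linear symmetries}\label{group}

\begin{defn}\label{symdef}
A \emph{linear symmetry} $\sigma$ over $F$ assigns a homeomorphism of
$\Pi X(x,y)$ to every arrangement $X$ over $F$ and all $x,y\in X(F)$, in such a
way that
\[\sigma(\gamma\cdot\delta)=\sigma\gamma\cdot\sigma\delta
\qquad\text{and}\qquad\sigma(f\gamma)=f(\sigma\gamma)\]
for all composable paths $\gamma,\delta$ and all linear maps $f$. The group of
linear symmetries is denoted $\A(F)$.
\end{defn}

The groups $\pi(X,x)$ are topologically finitely generated, so $\A(F)$ is a
profinite group. For an extension $E/F$ there is a restriction homomorphism
$\A(E)\to\A(F)$.

The Galois action on paths gives a continuous homomorphism
\[\rho\colon G_F\to\A(F).\]
Since the hyperplanes are rational and $\zeta\in F$, the group $G_F$ acts
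trivially on $H_1(X,\Fl)$. The automorphisms of a finitely generated pro-$\ell$
group that are trivial on $H_1(-,\Fl)$ form a pro-$\ell$ group, and
$\Pi X(x,y)$ is a torsor under $\pi(X,x)$. Hence $\rho$ factors through
$\Gal(F(\ell)/F)$.

\begin{lemma}\label{lines}
A linear symmetry that is trivial on all arrangements in $\Aff^1$ is trivial.
\end{lemma}

\begin{proof}
Two rational points $x,y$ of an arrangement $X$ are joined by a path in a
rational line. By Zariski's theorem, every element of $\pi(X,x)$ comes from a
sufficiently general rational line through $x$. So every path from $x$ to $y$ is
a product of two images of paths under linear maps from arrangements in
$\Aff^1$.
\end{proof}

\subsection{Localizing at a finite set}
Most arrangements are not aspherical, so it is convenient to define symmetries
on the groupoids $\Pi(V,\Sigma)$ instead. These are related in two ways. If
$\Sigma\subset\Sigma'$, then $X(V,\Sigma)\subset X(V,\Sigma')$. If
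$f\colon V\to V'$ is $F$--linear and kills no point of $\Sigma$, then $f$ maps
$X(V,\Sigma)$ to $X(V',f\Sigma)$.

\begin{prop}\label{local}
To give a linear symmetry over $F$ is the same as to give continuous
automorphisms of the groupoids $\Pi(V,\Sigma)$, $\Sigma\subset\Proj(V)(F)$, that
fix the objects and commute with these two kinds of maps.
\end{prop}

\begin{proof}
A linear symmetry acts on the inverse limits $\Pi(V,\Sigma)$ and is determined
by this action. Conversely, suppose that compatible automorphisms are given. Let
$X$ be an arrangement containing $\Sigma$, and let $x\in\Sigma$. It is enough to
show that the kernel $K$ of $\pi(X(V,\Sigma),x)\to\pi(X,x)$ is preserved.

For $p\in X(F)$, let $K_p\subset K$ be the kernel of the map to
$\pi(X(V,\Sigma\cup\{p\}),x)$. Each $K_p$ is normal and is preserved. Let
$\Sigma\subset X'\subset X$, where $X'$ is an arrangement, and let $H$ be a
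hyperplane removed in $X'$ but not in $X$. Since $F$ is infinite, there is a
rational point $p\in H\cap X$. By compactness, a meridian of $H$ in $\pi(X',x)$
lifts to a compatible system of meridians of $H$ in all smaller arrangements
containing $\Sigma$. This system lies in $K_p$, because no arrangement
containing $p$ removes $H$. Hence the closed subgroup generated by the $K_p$ has
the same image as $K$ in every $\pi(X',x)$, and so it equals $K$.
\end{proof}

\section{Extending symmetries via fixed points}\label{extension}

In this section $E=F(\theta)$ is an extension of degree $\ell$ with
$\theta^\ell\in F$. We compare $\A(E)$ with $\A(F)$. The idea is that an
arrangement over $E$ is a component of the fixed locus of a linear automorphism
of an arrangement over $F$.

Let $V$ be a vector space over $E$, and let $V_F$ be the same space regarded
over $F$. Multiplication by $\theta$ is $F$--linear and induces a projective
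transformation $T$ of $\Proj(V_F)$ of order $\ell$. We have
\[V_F\otimes_FE=V_0\oplus\dots\oplus V_{\ell-1},\]
where $V_j$ is the eigenspace with eigenvalue $\zeta^j\theta$. The fixed locus
of $T$ is the disjoint union of the $\Proj(V_j)$. The multiplication map
$V_F\otimes_FE\to V$ identifies $V_0$ with $V$, naturally in $V$. Extending
scalars and restricting to $V_0$ gives a bijection
\begin{equation}\label{forms}
\Hom_F(V_F,F)\cong\Hom_E(V,E),
\end{equation}
whose inverse is $h\mapsto\Tr_{E/F}\circ h$.

\begin{prop}\label{fixed}
For every finite nonempty $\Sigma\subset\Proj(V)(E)$ we have
\[\Pi(V,\Sigma)=\Pi(V_F,\Sigma)^T,\]
where the left side is formed over $E$ and the right side over $F$.
\end{prop}

\begin{proof}
By \eqref{forms}, the intersection of $X(V_F,\Sigma)$ with $\Proj(V_0)$ is
$X(V,\Sigma)$. The $T$--stable arrangements are cofinal among those containing
$\Sigma$. The statement now follows from Lemmas~\ref{standard}(b)
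and~\ref{smith}(a).
\end{proof}

A linear symmetry over $F$ does not yet act on the right side, since the points
of $\Sigma$ are not rational. This is our next task.

\subsection{Paths to irrational points}
Take $V=E$ and put $P=\Proj(E_F)$. The fixed points of $T$ in $P$ are $\ell$
points $o_0,\dots,o_{\ell-1}\in P(E)$. They are permuted transitively by $G_F$,
with stabilizer $G_E$. By \eqref{forms} they lie on no $F$--hyperplane. The
group $E^*$ acts linearly on $P$, commutes with $T$ and fixes each $o_j$. We
write $o=o_0$.

Let $\Omega\subset P(F)$ be a finite nonempty $T$--stable set, put
$Z_\Omega=X(E_F,\Omega)$, and let $x\in\Omega$. A symmetry $\sigma\in\A(F)$ acts
on $\Pi(E_F,\Omega)$ and commutes with $T$. By Lemma~\ref{smith}(b), there is
therefore a unique action of $\A(F)$ by homeomorphisms on
$\coprod_j\Pi Z_\Omega(x,o_j)$ such that
\begin{equation}\label{define}
\sigma\delta\cdot(T\sigma\delta)^{-1}=\sigma\big(\delta\cdot(T\delta)^{-1}\big).
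\end{equation}
The uniqueness shows that this action is compatible with enlarging $\Omega$ and
with multiplication by elements of $E^*$. It also shows that
\begin{equation}\label{semilinear}
\sigma(\gamma\cdot\delta)=\sigma\gamma\cdot\sigma\delta
\end{equation}
for every path $\gamma$ from a point of $\Omega$ to $x$.

By \eqref{semilinear}, the endpoint of $\sigma\delta$ depends only on $\sigma$
and on the endpoint of $\delta$. We obtain an action of $\A(F)$ on the set
$\{o_0,\dots,o_{\ell-1}\}$, independent of $\Omega$ and $x$. The Galois action
on paths satisfies \eqref{define}, so $\rho(G_F)$ acts on this set in the usual
way.

\begin{lemma}\label{points}
A symmetry $\sigma\in\A(F)$ extends to paths between $E$--points of arrangements
over $F$, compatibly with composition and with linear maps over $F$, if and only
if $\sigma o=o$. The extension is unique.
\end{lemma}

\begin{proof}
Suppose that $\sigma o=o$. First let $U\subset P$ be an arrangement over $F$.
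Choose $\Omega\subset U(F)$ as above and $x\in\Omega$. By \eqref{semilinear},
the action of $\sigma$ on $\Pi Z_\Omega(x,o)$ descends to the quotient
$\Pi U(x,o)$. It extends by composition to paths from any point of $U(F)$ to
$o$. The result does not depend on $\Omega$ or $x$, and it is compatible with
shrinking $U$ and with multiplication by $E^*$.

Now let $Z\subset\Proj(M)$ be any arrangement over $F$, and let $z\in Z(E)$.
Tensoring \eqref{forms} with $M$ gives
\[\Hom_F(E_F,M)\cong M\otimes_FE.\]
Hence there is an $F$--linear map $f\colon E_F\to M$ with $f(o)=z$, and it is
unique up to composition with multiplication by an element of $E^*$. The
preimage $U=f^{-1}Z$ is an arrangement. Every path from a rational point of $Z$
to $z$ has the form $\gamma\cdot f\delta$, where $\delta\in\Pi U(x,o)$ for some
$x\in U(F)$ and $\gamma$ has rational endpoints. Put
\begin{equation}\label{general}
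\sigma(\gamma\cdot f\delta)=\sigma\gamma\cdot f(\sigma\delta).
\end{equation}
This is independent of $x$ and $\delta$ by \eqref{semilinear}, and it is
independent of $f$ because of the compatibility with $E^*$. If $z$ is rational,
then $f$ is a constant map and we recover the original action. For a linear map
$h\colon Z\to Z'$ we may use $hf$ at the point $h(z)$, so \eqref{general}
commutes with $h$.

Finally, a path between two $E$--points has the form
$\epsilon^{-1}\cdot\epsilon'$, where $\epsilon$ and $\epsilon'$ start at a
rational point. We send it to $(\sigma\epsilon)^{-1}\cdot\sigma\epsilon'$. This
is well defined, since \eqref{general} respects composition with paths between
rational points.

Conversely, any extension commutes with $T$ and so satisfies \eqref{define}. It
follows that $\sigma o=o$ and that the extension agrees with ours on paths to
$o$. It also satisfies \eqref{general}, so it agrees with ours everywhere.
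\end{proof}

\subsection{The image of $\A(E)$}

\begin{thm}\label{descent}
The restriction $\A(E)\to\A(F)$ is injective, and its image is the stabilizer of
$o$. In particular, $\rho$ induces a bijection $G_F/G_E\to\A(F)/\A(E)$.
\end{thm}

\begin{proof}
Let $\tau\in\A(E)$. It acts on paths between $E$--points of arrangements over
$F$. By Lemma~\ref{points}, its restriction to $F$ fixes $o$ and determines this
action, and hence determines the action of $\tau$ on every $\Pi(V_F,\Sigma)$.
The map $\Pi(V,\Sigma)\to\Pi(V_F,\Sigma)$ is induced by the $E$--linear
inclusion of $V_0$, so it commutes with $\tau$. It is injective by
Proposition~\ref{fixed}. Thus $\tau$ is determined by its restriction.

Now let $\sigma\in\A(F)$ fix $o$. By Lemma~\ref{points} it acts on
$\Pi(V_F,\Sigma)$ and commutes with $T$. By Proposition~\ref{fixed} it therefore
acts on $\Pi(V,\Sigma)$. These actions are compatible with enlarging $\Sigma$.
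They commute with $E$--linear maps, because such maps are $F$--linear and the
identification $V=V_0$ is natural. Proposition~\ref{local} gives an element
$\tau\in\A(E)$.

It remains to check that $\tau$ restricts to $\sigma$. Let $V=M\otimes_FE$ and
$\Sigma\subset\Proj(M)(F)$. By \eqref{forms}, the $F$--linear map
$1\otimes\Tr_{E/F}\colon V_F\to M$ induces the identity $V_0=V\to M\otimes_FE$.
The natural surjection $\Pi(V,\Sigma)\to\Pi(M,\Sigma)$ thus factors as
\[\Pi(V,\Sigma)\longrightarrow\Pi(V_F,\Sigma)\longrightarrow\Pi(M,\Sigma).\]
The first map carries $\tau$ to $\sigma$ by construction, and the second
commutes with $\sigma$.

The last assertion holds because both quotients are identified with
$\{o_0,\dots,o_{\ell-1}\}$.
\end{proof}

\section{Relation with the Galois group}\label{relation}

We can now state the main result.

\begin{thm}\label{main}
Let $F$ be a field of characteristic zero containing the $\ell$th roots of
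unity.
\begin{enumerate}
\item[(a)] The maps $\rho\colon\Gal(F(\ell)/F)\to\A(F)$ and
$\A(F(\ell))\to\A(F)$ are injective, and
\[\A(F)=\A(F(\ell))\rtimes\Gal(F(\ell)/F).\]
\item[(b)] If every polynomial of degree at most $\ell$ over $F(\ell)$ splits,
then $\rho$ is an isomorphism. This holds for every $F$ when $\ell=2$, and for
every $\ell$ when $G_F$ is a pro-$\ell$ group.
\end{enumerate}
\end{thm}

Part (a) will follow from Theorem~\ref{descent}. For part (b) we need to show
that $\A(F(\ell))$ is trivial. In the next two subsections we fix an extension
$L$ of $F$ over which every polynomial of degree at most $\ell$ splits, and a
symmetry $\sigma\in\A(L)$. Arrangements, polynomials and endpoints of paths are
taken over $L$.

\subsection{Polynomial maps}
By definition $\sigma$ commutes only with linear maps. We shall show that it
also commutes with $t\mapsto t^\ell$, which amounts to the distribution relation
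for polylogarithms. The use of lines in configuration spaces below is modelled
on the decomposition relations of \cite{KRS1}.

Let $Z\subset\Aff^N$ be an affine arrangement, and let
$\phi\colon\Aff^1\to\Aff^N$ be a polynomial map whose image meets $Z$. We say
that $\phi$ is an \emph{equivariant} map to $Z$ if there is an arrangement
$B\subset\phi^{-1}Z$ such that $\phi\colon B\to Z$ commutes with $\sigma$ on
paths. The same then holds for every smaller $B$.

Let $C_k$ be the affine arrangement of tuples $(r_0,r_1,c_1,\dots,c_k)$ in which
the $c_i$ are distinct and different from $r_0$ and $r_1$.

\begin{lemma}\label{join}
Let $\chi(t)=(r_0(t),r_1(t),c_1(t),\dots,c_k(t))$ be an equivariant map to
$C_k$. Let $\Lambda(t,s)$ be a polynomial map to $\Aff^N$ of degree at most one
in $s$. Suppose that $\Lambda(t,s)\in Z$ whenever $t$ lies in some fixed
arrangement in $\Aff^1$ and $s\neq c_i(t)$ for all $i$. If
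$\phi(t)=\Lambda(t,r_0(t))$ is an equivariant map to $Z$, then so is
$\psi(t)=\Lambda(t,r_1(t))$.
\end{lemma}

\begin{proof}
Choose one arrangement $B\subset\Aff^1$ on which all the hypotheses hold. Let
$C'\to C_k$ be the family of punctured lines $\{s\neq c_1,\dots,c_k\}$. It is an
arrangement, and the sections $s=r_0$ and $s=r_1$ are linear maps, which we
denote $R_0$ and $R_1$.

Let $\gamma$ be a path from $b$ to $b'$ in $B$. Choose a path $e$ from $r_0(b)$
to $r_1(b)$ in the fibre over $\chi(b)$. By Lemma~\ref{standard}(a), there is a
unique path $e'$ in the fibre over $\chi(b')$ such that
\begin{equation}\label{transport}
e\cdot R_1\chi(\gamma)=R_0\chi(\gamma)\cdot e'
\end{equation}
in $C'$. The lemma gives a path with the analogous property in the pullback of
$C'$ to $B$, and by uniqueness it is again $e'$. This pullback is mapped to $Z$
by $\Lambda$. Writing $\Lambda_b=\Lambda(b,-)$, we conclude that
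\eqref{transport} implies
\begin{equation}\label{square}
\Lambda_b(e)\cdot\psi(\gamma)=\phi(\gamma)\cdot\Lambda_{b'}(e').
\end{equation}
All maps in \eqref{transport} commute with $\sigma$. Hence \eqref{transport},
and therefore \eqref{square}, also holds for $\sigma\gamma$, $\sigma e$ and
$\sigma e'$. On the other hand we may apply $\sigma$ to \eqref{square}, and it
commutes with $\phi$ and with the linear maps $\Lambda_b$ and $\Lambda_{b'}$.
Comparing the two identities gives $\psi(\sigma\gamma)=\sigma\psi(\gamma)$.
\end{proof}

\begin{prop}\label{poly}
Every polynomial map of degree at most $\ell$ whose image meets an affine
arrangement $Z$ is an equivariant map to $Z$.
\end{prop}

\begin{proof}
We use induction on the degree $m$. Maps of degree at most one are linear, so
let $2\leq m\leq\ell$. All polynomials whose zeros are removed below have degree
at most $m$, so these zeros lie in $L$.

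Suppose first that $Z$ is the space of $(k+1)$--tuples of distinct points of
$\Aff^1$, and that
\[\psi(t)=(p_1(t),\dots,p_k(t),t^m)\]
with distinct polynomials $p_i$ of degree less than $m$. Choose a root
$\alpha_i\in L$ of $t^m-p_i(t)$, and write $t^m-p_i(t)=(t-\alpha_i)q_i(t)$. Put
\[\Lambda(t,s)=\psi(t)+s\,(\alpha_1,\dots,\alpha_k,t).\]
The differences of the coordinates of $\Lambda$ are
\[p_i(t)-p_j(t)+s(\alpha_i-\alpha_j)\qquad\text{and}\qquad
(t-\alpha_i)\big(q_i(t)+s\big).\]
Remove the points $\alpha_i$ and the zeros of the $p_i-p_j$ from the $t$--line.
The differences then vanish only when $s$ is the value of one of finitely many
nonzero polynomials of degree less than $m$. Take these polynomials, without
repetition, as the $c_i$ in Lemma~\ref{join}. Take $r_1=0$ and
$r_0=\lambda-t^{m-1}$, where $\lambda\in L$ is chosen so that $r_0$ is none of
the $c_i$. The last coordinate of $\phi(t)=\Lambda(t,r_0(t))$ is $\lambda t$.
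Thus $\phi$ and $\chi$ have degree less than $m$ and are equivariant by
induction. By Lemma~\ref{join}, so is $\psi$.

In general, write $\psi(t)=p(t)+t^mw$, where $w$ is a constant vector and $p$
has degree less than $m$. Put $\Lambda(t,s)=p(t)+sw$. The equation of a
hyperplane removed in $Z$ pulls back either to a nonzero polynomial in $t$ of
degree less than $m$, or to a nonzero constant times $s-c(t)$ with $\deg c<m$.
Remove the zeros of the former, and let $c_1,\dots,c_k$ be the distinct
polynomials occurring in the latter. Take $r_1=t^m$, and let $r_0$ be a constant
different from all the $c_i$. Then $\phi$ is equivariant by induction. Up to the
order of the coordinates, $\chi$ is a map of the first kind followed by an
inclusion of arrangements, so it is equivariant too. Lemma~\ref{join} finishes
the proof.
\end{proof}

\subsection{Cyclic covers}
We now use the fact, due to Anderson and Ihara \cite{AI}, that covers of genus
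zero detect all pro-$\ell$ paths in a punctured line. We include the argument.

For a finitely generated free pro-$\ell$ group $\pi$, let $I$ be the
augmentation ideal of $\Fl[[\pi]]$ and put $D_n\pi=\{g\mid g-1\in I^n\}$. These
are open characteristic subgroups with trivial intersection, and $D_1\pi=\pi$.
We say that a path $\gamma$ is \emph{fixed modulo $D_n$} if
$\gamma^{-1}\cdot\sigma\gamma\in D_n\pi$.

\begin{lemma}\label{generic}
For every arrangement $X\subset\Aff^1$ and every $n\geq1$, there is a finite set
such that all paths in $X$ with endpoints outside this set are fixed modulo
$D_n$.
\end{lemma}

\begin{proof}
The case $n=1$ is trivial. Assume the statement for $n$ and all $X$. Let
$X=\Aff^1\backslash S$. For $c\in S$, consider the cyclic cover
\[q_c\colon X_c\to X,\qquad q_c(t)=t^\ell+c.\]
Here $X_c$ is an arrangement, and all points over $X(L)$ are rational. By
Proposition~\ref{poly}, $q_c$ commutes with $\sigma$ on some arrangement
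$B\subset X_c$. Every path in $X_c$ with endpoints in $B$ comes from $B$, so
$q_c$ commutes with $\sigma$ on all such paths.

Let $\gamma$ be a path in $X$ and put $g=\gamma^{-1}\cdot\sigma\gamma$. Lift
$\gamma$ to $X_c$ and apply the induction hypothesis there. If the endpoints of
$\gamma$ avoid a suitable finite set, we find that $g\in D_n\pi_c$ for all
$c\in S$. Here $\pi_c$ is the subgroup of loops whose winding number around $c$
is divisible by $\ell$.

Choose meridians $m_b$, $b\in S$, that freely generate $\pi$. Then $\Fl[[\pi]]$
is the ring of noncommutative power series in the variables $u_b=m_b-1$. For
$h\in\pi_c$, the linear term of $h-1$ does not involve $u_c$. Hence $g-1$ has no
terms of degree less than $n$, and its term of degree $n$ does not involve
$u_c$. As this holds for every $c$, that term is zero, and $g\in D_{n+1}\pi$.
\end{proof}

\begin{prop}\label{trivial}
$\A(L)=1$.
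\end{prop}

\begin{proof}
By Lemma~\ref{lines}, it suffices to consider an arrangement $X\subset\Aff^1$.
We use fixed points once more to deal with the exceptional endpoints.

Fix $n$ and $x\in X(L)$. Let $T$ be the rotation $z\mapsto x+\zeta(z-x)$, and
put $X'=\bigcap_jT^jX$ and $\pi=\pi(X',x)$. By Lemma~\ref{smith}(a) we have
$\pi^T=1$. By compactness there is an $N$ such that
\[u^{-1}\cdot Tu\in D_N\pi\quad\Longrightarrow\quad u\in D_n\pi.\]
Let $\delta$ be a path from $x$ to $y$ in $X'$, and write
$\sigma\delta=u\cdot\delta$. Then
\[\sigma(\delta^{-1}\cdot T\delta)
=\delta^{-1}\cdot(u^{-1}\cdot Tu)\cdot T\delta.\]
For all but finitely many $y$, Lemma~\ref{generic} shows that the path
$\delta^{-1}\cdot T\delta$ from $y$ to $Ty$ is fixed modulo $D_N$, and so
$u\in D_n\pi$. Thus all paths in $X$ from $x$ to such a $y$ are fixed modulo
$D_n$.

Given two points $x,x'\in X(L)$, choose $y$ suitable for both. It follows that
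every path from $x$ to $x'$ is fixed modulo $D_n$. Since $n$ is arbitrary, every
such path is fixed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every finite subextension $E$ of $F(\ell)/F$ is a tower of Kummer extensions of
degree $\ell$. Applying Theorem~\ref{descent} at each step, we see that $\A(E)$
is a subgroup of $\A(F)$ and that
\begin{equation}\label{cosets}
G_F/G_E\longrightarrow\A(F)/\A(E)
\end{equation}
is bijective. Finitely many arrangements, points and linear maps over $F(\ell)$
are always defined over one such $E$. Hence $\A(F(\ell))=\bigcap_E\A(E)$.

If $\rho(g)\in\A(F(\ell))$, then $g$ lies in every $G_E$ by \eqref{cosets}, so
$g$ is trivial on $F(\ell)$. Thus $\rho$ is injective on $\Gal(F(\ell)/F)$ and
its image meets $\A(F(\ell))$ trivially.

An element $\sigma\in\A(F)$ determines by \eqref{cosets} a compatible family of
cosets of the $G_E$. By compactness they have a common element $g$, and then
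$\rho(g)^{-1}\sigma\in\A(F(\ell))$. Moreover, $G_F$ permutes the arrangements,
points and linear maps over $F(\ell)$, so $\rho(G_F)$ normalizes $\A(F(\ell))$.
This proves (a).

The first assertion of (b) follows from (a) and Proposition~\ref{trivial}. The
field $F(2)$ is quadratically closed, and $F(\ell)=\Fb$ if $G_F$ is pro-$\ell$.
This gives the second.
\end{proof}

We end with the two consequences announced in the introduction. Let
$X=\Aff^1\backslash S$ with $S\subset F$ finite, and let $\gamma$ be a path
between points of $X(F)$. In the notation of the proof of Lemma~\ref{generic},
expand
\[\gamma^{-1}\cdot g\gamma=\sum_wI_w(\gamma)(g)\,w,\qquad g\in\Gal(F(\ell)/F),\]
where $w$ runs over the words in the $u_b$. The coefficients $I_w(\gamma)$ are
the reductions modulo $\ell$, in Magnus coordinates, of the $\ell$--adic
multiple polylogarithms with arguments in $F$; compare \cite{Wojtkowiak}. The
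first consequence is the \'etale form of Goncharov's universality conjecture.

\begin{cor}\label{universal}
For every $\ell$, and every $F$ as in Theorem~\ref{main}, the functions
$I_w(\gamma)$ generate the algebra of all continuous functions
$\Gal(F(\ell)/F)\to\Fl$.
\end{cor}

\begin{proof}
They separate points by Lemma~\ref{lines} and Theorem~\ref{main}(a). A unital
algebra of continuous $\Fl$--valued functions that separates the points of a
profinite set contains all continuous functions.
\end{proof}

Let $\Z/\ell^r(1)$ be the $\A(F)$--module
$\pi(\Aff^1\backslash\{0\},1)/\ell^r$, and let $\Z/\ell^r(n)$ be its $n$th
tensor power.

\begin{cor}\label{cohomology}
Under the hypothesis of Theorem~\ref{main}\textup{(b)}, in particular for
$\ell=2$ and every field of characteristic zero, the motivic cohomology of $F$
is given by continuous group cohomology:
\[H^i(F,\Z/\ell^r(n))\cong H^i(\A(F),\Z/\ell^r(n)),\qquad 0\leq i\leq n.\]
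\end{cor}

\begin{proof}
By the theorem of Rost and Voevodsky \cite{V2,Vl}, for every field $K$ of
characteristic zero the map
$H^i(K,\Z/\ell^r(n))\to H^i(G_K,\mu_{\ell^r}^{\otimes n})$ is an isomorphism for
$i\leq n$. For $i=n$ its source is the Milnor group $K_n^M(K)/\ell^r$. Every
element of $F(\ell)$ is an $\ell$th power, so $H^j(G_{F(\ell)},\Fl)=0$ for
$j>0$. By the Hochschild--Serre spectral sequence, $G_F$ and $\Gal(F(\ell)/F)$
have the same cohomology with coefficients in $\mu_{\ell^r}^{\otimes n}$. Now
apply Theorem~\ref{main}(b).
\end{proof}

For $\ell=2$, $i=1$ and $n=2$, the coefficient sequence becomes
\[0\to K_3^{\mathrm{ind}}(F)/2^r\to H^1(\A(F),\Z/2^r(2))\to K_2(F)[2^r]\to0.\]
The left term is the group that the extended Bloch group was designed to
describe, taken modulo $2^r$. Corollary~\ref{cohomology} extends this
description by linear configurations and paths to every weight.

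\section*{Appendix}

Here we supply the proof of Lemma~\ref{standard}. It is the usual argument for
arrangements of fibre type, as in Falk and Randell \cite{FR}, except that the
hyperplanes we add must avoid a given finite set.

\begin{proof}[Proof of Lemma~\ref{standard}]
(a) We may work over $\C$. The map $Z\to B$ is a locally trivial bundle with the
continuous section $s=1+\sum_i|c_i(b)|$. Hence
$\pi_1(Z)=\Phi\rtimes\pi_1(B)$, where $\Phi$ is the free fundamental group of a
fibre. The action on $H_1(\Phi)$ is trivial, so $\pi_1(B)$ acts on the
pro-$\ell$ completion of $\Phi$ through a pro-$\ell$ group. The pro-$\ell$
completion of $\pi_1(Z)$ is therefore $\pi(Z_b)\rtimes\pi(B)$.

(b) Call an affine arrangement \emph{fibred} if it is a point, or if it is
obtained as in (a) from a fibred arrangement $B$ and affine functions $c_i$.
Arrangements in $\Aff^1$ are fibred.

Let $X$ be fibred. Comparing the Hochschild--Serre and Leray spectral sequences
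shows, by (a) and induction, that $H^*(\pi(X),\Fl)\to H^*(X,\Fl)$ is an
isomorphism. Every finite $\Fl[[\pi(X)]]$--module is an iterated extension of
trivial modules. So the same holds with coefficients in any such module, and
hence for every connected finite cover of $X$ with $\ell$--group monodromy. In
the limit over these covers the group cohomology vanishes in positive degrees.
Thus $X$ is aspherical.

It remains to show that every arrangement $X\supset\Sigma$ contains a fibred
arrangement that contains $\Sigma$, for then $X(V,\Sigma)$ is a directed inverse
limit of aspherical varieties. We use induction on the dimension. Write $X$ as
the complement of distinct hyperplanes $H_i$ in $\Aff^n$. Choose a rational
direction that is parallel to no $H_i$, and such that the line in this direction
through each point of $\Sigma$ meets the $H_i$ in distinct points. These are
nonempty open conditions, because $\Sigma\subset X$. Make this direction the
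last coordinate axis. Then $H_i$ is the graph of an affine function $c_i$ on
$\Aff^{n-1}$, and the $c_i$ take distinct values at each point of the image of
$\Sigma$. By induction there is a fibred arrangement $B$ that contains this
image and on which the $c_i$ are everywhere distinct. The part of $X$ over $B$
is the required arrangement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AI} G Anderson, Y Ihara, \emph{Pro-$l$ branched coverings of
$\mathbf P^1$ and higher circular $l$--units}, Ann. of Math. 128 (1988)
271--293.

\bibitem{BMS} A Beilinson, R MacPherson, V Schechtman, \emph{Notes on motivic
cohomology}, Duke Math. J. 54 (1987) 679--710.

\bibitem{Bredon} G\,E Bredon, \emph{Introduction to compact transformation
groups}, Academic Press (1972).

\bibitem{DZ} J\,L Dupont, C\,K Zickert, \emph{A dilogarithmic formula for the
Cheeger--Chern--Simons class}, Geom. Topol. 10 (2006) 1347--1372.

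\bibitem{FR} M Falk, R Randell, \emph{The lower central series of a fiber-type
arrangement}, Invent. Math. 82 (1985) 77--88.

\bibitem{Goncharov} A\,B Goncharov, \emph{Polylogarithms in arithmetic and
geometry}, Proceedings of the International Congress of Mathematicians
(Z\"urich, 1994), Birkh\"auser (1995) 374--387.

\bibitem{KRS1} A Kupers, D Rudenko, I Sierra, \emph{The Goncharov Lie coalgebra
of a field}, arXiv:2606.23863.

\bibitem{KRS2} A Kupers, D Rudenko, I Sierra, \emph{Mixed Tate motives over
number fields}, arXiv:2608.26392.

\bibitem{LS} P Lochak, L Schneps, \emph{A cohomological interpretation of the
Grothendieck--Teichm\"uller group}, with an appendix by C Scheiderer, Invent.
Math. 127 (1997) 571--600.

\bibitem{Neumann} W\,D Neumann, \emph{Extended Bloch group and the
Cheeger--Chern--Simons class}, Geom. Topol. 8 (2004) 413--474.

\bibitem{Pop} F Pop, \emph{Finite tripod variants of I/OM}, Invent. Math. 216
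(2019) 745--797.

\bibitem{PT} F Pop, A Topaz, \emph{A linear variant of GT}, preprint (2021).

\bibitem{Suslin} A\,A Suslin, \emph{$K_3$ of a field and the Bloch group}, Trudy
Mat. Inst. Steklov. 183 (1990) 180--199.

\bibitem{V2} V Voevodsky, \emph{Motivic cohomology with
$\mathbf Z/2$--coefficients}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003)
59--104.

\bibitem{Vl} V Voevodsky, \emph{On motivic cohomology with
$\mathbf Z/l$--coefficients}, Ann. of Math. 174 (2011) 401--438.

\bibitem{Wojtkowiak} Z Wojtkowiak, \emph{On $\ell$--adic iterated integrals I:
Analog of Zagier conjecture}, Nagoya Math. J. 176 (2004) 113--158.

\end{thebibliography}

\end{document}
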